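\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb C}
\def\GG{\mathbb G}
\def\PP{\mathbb P}
\def\fg{\mathfrak g}
\def\fb{\mathfrak b}
\def\ft{\mathfrak t}
\def\II{\mathcal I}
\def\KK{\mathcal K}
\def\ZZ{\mathcal Z}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\HH{\mathbf H}
\def\one{\mathbf 1}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
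\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pr}{pr}
\newcommand{\RHom}{R\mathcal{H}om}

\begin{document}

\title[A Peterson isomorphism for Hessenberg varieties]{A Peterson isomorphism for every regular nilpotent Hessenberg variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Peterson's theorem identifies the quantum cohomology ring of a flag variety with the coordinate ring of an open subset of the Peterson variety of the Langlands dual group. Horiguchi and Shirato showed in type $A$ that passing to an arbitrary regular nilpotent Hessenberg variety amounts to inserting further formal parameters into the presentation of this ring. In this paper we construct a geometric theory behind these parameters, in all Lie types. A Hessenberg space $H$ determines a perversity on the spaces of quasimaps to the dual flag variety, and the intersection cohomology classes given by conditions at one point of the curve form a ring. We prove that this is the coordinate ring of $\Hess(N,H)$ in the open opposite Schubert cell.

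As an application, we obtain invariants of quasimap spaces with one quantum parameter for each positive root, and a residue formula for them. In type $A$ we identify the polynomials of Horiguchi and Shirato with Chern classes on Laumon spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Regular nilpotent Hessenberg varieties belong to the family of subvarieties of flag varieties studied by De Mari, Procesi, and Shayman \cite{dMPS}. One of them, the Peterson variety, governs the rational curves on the Langlands dual flag variety. The purpose of this paper is to show that each of the others also arises from those curves.

Let $G$ be a complex simple group of adjoint type, $B$ a Borel subgroup, and $N$ a sum of nonzero simple root vectors. A \emph{Hessenberg space} is a $B$-stable subspace $H\subset\fg$ containing $\fb$. It is determined by the set $\Phi_H$ of positive roots $\beta$ with $\fg_{-\beta}\subset H$, and it defines the variety
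\[
\Hess(N,H)=\{gB\in G/B\mid \Ad(g^{-1})N\in H\}.
\]
We write $\ZZ(N,H)_e$ for the scheme cut out by this condition in the open opposite Schubert cell $\Omega_e^\circ=U^-B/B$. The Peterson variety corresponds to the space $H_0$ for which $\Phi_{H_0}$ is the set of simple roots. Let $X$ be the flag variety of the Langlands dual group. Peterson's theorem is the isomorphism
\begin{equation}\label{eq:Peterson}
\C[\ZZ(N,H_0)_e]\cong QH^*(X);
\end{equation}
see \cite{Kim,Kos96,Rie}. All cohomology has complex coefficients.

In type $A$, Horiguchi and Shirato \cite{HS} presented $\C[\ZZ(N,H)_e]$ for every $H$. They deformed the presentation of $QH^*(X)$ from \cite{CF,GK} by one parameter $q_{rs}$ for each root in $\Phi_H$. The same deformation underlies Fulton's universal Schubert polynomials \cite{Ful}, and it is developed further in \cite{Hor1,Hor2}. The new parameters cannot be Novikov variables in the usual sense, since their number exceeds the rank of $H_2(X)$. This raises the question of what replaces the \emph{right hand side} of \eqref{eq:Peterson}. As far as we know, no such object has been constructed, even in type $A$.

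Our answer uses Drinfeld's compactification $Q_d$ of the space of maps $\PP^1\to X$ of degree $d$. A point of $Q_d$ is a map of possibly smaller degree together with \emph{defects} $\gamma_1,\dots,\gamma_m$ at distinct points of $\PP^1$. Each defect is a sum of positive roots of $G$. The defects stratify $Q_d$, and to a stratum of complex codimension $c>0$ we assign the perversity
\[
\begin{cases}
c-1&\text{if some $\gamma_k$ belongs to $\Phi_H$},\\
c&\text{otherwise.}
\end{cases}
\]
Let $IH^*(Q_d;H)$ be the resulting intersection cohomology. It receives a map from the usual intersection cohomology $IH^*(Q_d)$, and the two agree for $H=\fg$.

We call a family of classes on the spaces $Q_d$ \emph{local} if it depends only on the behavior of a quasimap at $0\in\PP^1$. Let $QH^*(X;H)$ be the image of the local families in $\prod_d IH^*(Q_d;H)$. We multiply two local families by placing one at $0$ and the other at $\infty$. The precise definitions are in Section~\ref{sec:main}; they use only the local product structure of $Q_d$. Writing $|\beta|$ for the height of $\beta$, we can state our main theorem.

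\begin{theorem}\label{thm:intro}
For every Hessenberg space $H$, this product makes $QH^*(X;H)$ a commutative and associative graded ring, and there is an isomorphism
\[
\C[\ZZ(N,H)_e]\cong QH^*(X;H).
\]
For $H=\fg$, the component of $\Ad(u^{-1})N$ in $\fg_{-\beta}$ corresponds to a family $q_\beta$ of degree $2(|\beta|+1)$. On each $Q_d$ with $d\ge\beta$ this is, up to a scalar, the only class of that degree supported on the quasimaps with defect at least $\beta$ at $0$.
\end{theorem}

Thus the equations of regular nilpotent Hessenberg varieties are classes of degenerate curves. The ring $QH^*(X;H)$ is a flat deformation of $H^*(X)$ over $\Lambda_H=\C[q_\beta\mid\beta\in\Phi_H]$. Its equivariant version accounts in the same way for all regular Hessenberg varieties (Theorem~\ref{thm:main}). The next result explains why ordinary intersection theory sees only the Peterson variety.

\begin{corollary}\label{cor:intro}
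Under Theorem~\ref{thm:intro}, the kernel of the natural map $QH^*(X;\fg)\to\prod_dH_*(Q_d)$ to ordinary homology is the ideal of $\ZZ(N,H_0)_e$.
\end{corollary}

We also construct a canonical integral on $\bigoplus_d IH^*(Q_d)$ with values in $\Lambda_H$, which for $H=H_0$ is $q^d\int_{Q_d}$. It makes $QH^*(X;H)$ a Frobenius algebra, and it is computed by a sum over points of the Hessenberg variety (Theorem~\ref{thm:residue}).

In type $A$ the space $Q_d$ has a small resolution by flags of sheaves $\cS_1\subset\dots\subset\cS_n=\mathcal O^n$ on $\PP^1$, due to Laumon. Here the theory takes a concrete form.

\begin{theorem}\label{thm:introA}
In type $A_{n-1}$ our product is the cup product on Laumon spaces. The ring of Horiguchi and Shirato for a Hessenberg function $h$ is isomorphic to $QH^*(X;H(h))$, and their $q_{rs}$-quantized elementary symmetric polynomial $E_i^{(k)}$ corresponds to $c_i(\cS_k^*|_0)$.
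\end{theorem}

We now describe the work on which we build. Quot schemes were used to compute quantum products in \cite{Ber,CF,Chen}, and the use of the rotation of $\PP^1$ is due to Givental \cite{Giv}. An action of $\fg$ on $\bigoplus_dIH^*(Q_d)$ was constructed in \cite{FK,FFKM}. Braverman \cite{Bra} identified the localized equivariant intersection cohomology of based quasimaps with a Verma module, and the unit class with a Whittaker vector; see \cite{FFFR} for Laumon spaces. Section~\ref{sec:operators} and Proposition~\ref{prop:Verma} are versions of these results, proved here in the form we need. The relation between the dual nilradical and extensions across the boundary is studied in \cite{BG}. Our contribution is the ring of local families, the perversities attached to Hessenberg spaces, the integral, and their identification with the geometry of $\Hess(N,H)$. We do not reprove the comparison with stable maps contained in \eqref{eq:Peterson}, and our proofs do not use it.

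Sections~\ref{sec:Hess} and~\ref{sec:QM} collect facts about Hessenberg varieties and quasimaps, and Section~\ref{sec:main} states the main theorem. We construct operators in Section~\ref{sec:operators} and use them to determine the local families in Section~\ref{sec:local}. Section~\ref{sec:perversity} computes the effect of the perversity, and Section~\ref{sec:proof} completes the proof. The last two sections contain the residue formula and the results in type $A$.

\section{Regular nilpotent Hessenberg varieties}\label{sec:Hess}

In this section we fix notation and present the ring $\C[\ZZ(N,H)_e]$.

Let $\ft\subset\fb$ be a Cartan subalgebra, $W$ the Weyl group, and $\Phi^+$ the set of positive roots. Put $\nu=|\Phi^+|$. Let $\Gamma$ be the monoid generated by the simple roots $\alpha_1,\dots,\alpha_l$. We write $\gamma\le\gamma'$ if $\gamma'-\gamma\in\Gamma$, and $|\gamma|$ for the height. Since $H$ is $B$-stable, $\Phi_H$ is a lower ideal of $\Phi^+$ for this order. We write $\kappa\vdash\gamma$ if $\kappa$ is a multiset of positive roots with sum $\gamma$, and $\#\kappa$ for its cardinality.

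Fix root vectors $e_\beta,f_\beta$ with $[e_\beta,f_\beta]=\beta^\vee$, and an invariant form $(\ ,\ )$ on $\fg$. After conjugating by the torus we may assume that $(f_{\alpha_i},N)=-1$ for all $i$. The functions
\[
x_\lambda(y)=(\lambda,y)\quad(\lambda\in\ft),\qquad q_\beta(y)=(e_\beta,y)\quad(\beta\in\Phi^+)
\]
identify $\C[N+\fb^-]$ with a polynomial ring $\C[x,q]$. We set $\deg x_\lambda=2$ and $\deg q_\beta=2(|\beta|+1)$.

Let $I_1,\dots,I_l$ be homogeneous free generators of $\Sym(\ft)^W$. Extend $I_k$ to an invariant polynomial on $\fg$, and let $\tilde I_k\in\C[x,q]$ be its restriction. Then $\tilde I_k$ is homogeneous and equals $I_k(x)$ at $q=0$. Choose a homogeneous basis $\{\sigma_w\}_{w\in W}$ of $\Sym(\ft)$ over $\Sym(\ft)^W$ with $\deg\sigma_w=2\ell(w)$ and $\sigma_e=1$. For $s\in\ft$, let $\ZZ(N+s,H)_e\subset U^-$ be defined by the equations $(e_\beta,\Ad(u^{-1})(N+s))=0$ for $\beta\in\Phi^+\setminus\Phi_H$.

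\begin{proposition}\label{prop:presentation}
The map $u\mapsto\Ad(u^{-1})(N+s)$ induces an isomorphism
\[
\C[\ZZ(N+s,H)_e]\cong
\C[x,q]\big/\big(\tilde I_k-I_k(s),\ q_\beta\mid 1\le k\le l,\ \beta\notin\Phi_H\big).
\]
The $\sigma_w(x)$ generate $\C[x,q]$ as a module over $\C[\tilde I_1,\dots,\tilde I_l,q]$.
\end{proposition}

\begin{proof}
By Kostant's theorem \cite[Theorem~1.2]{Kos78}, the map $(\tilde I_k)_k\colon N+\fb^-\to\C^l$ is a trivial principal $U^-$-bundle. This gives the first assertion. The second follows from the graded Nakayama lemma.
\end{proof}

\section{Quasimap spaces}\label{sec:QM}

In this section we recall the geometry of $Q_d$ and filter its intersection cohomology.

Let $\check G$ be the simply connected dual group, $X=\check G/\check B$, and $o\in X$ the base point. The open cell is $\check U^-o$. The weights of $\check G$ span $\ft$, and degrees of curves in $X$ lie in $\Gamma$. Let $L_\lambda$ be the line bundle on $X$ of weight $\lambda$, with the convention that dominant weights give nef bundles. First Chern classes identify $H^*_{\check G}(X)$ with $\Sym(\ft)$. We normalize $\int_X\sigma_{w_0}=1$.

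Put $C=\PP^1$, with coordinate $z$, and let $V_i$ be the fundamental representations of $\check G$. A \emph{quasimap} of degree $d=\sum d_i\alpha_i$ is a tuple $u=(u_i)$ of nonzero sections of $V_i\otimes\mathcal O(d_i)$, each up to a scalar, which defines a rational map to $X\subset\prod\PP(V_i)$. Quasimaps form a projective variety $Q_d$ with an action of $\check G\times\PGL_2$. We put $Q_d=\emptyset$ for $d\notin\Gamma$.

The \emph{defect} of $u$ is the divisor $\sum_i\alpha_i\operatorname{div}(u_i)$. Write it as $\sum_{k=1}^m\gamma_kp_k$ with distinct $p_k$ and nonzero $\gamma_k$. The multiset $\{\gamma_1,\dots,\gamma_m\}$ is the \emph{type} of $u$. Let $M_d\subset Q_d$ be the open set of maps, that is, of quasimaps without defect. We write $u+\beta p$ for the result of adding the defect $\beta$ at $p$.

The universal line bundles on $C\times Q_d$ are again denoted by $L_\lambda$. The map $(p,u)\mapsto(p,u+\beta p)$ pulls $L_\lambda$ back to $L_\lambda\otimes T_C^{\langle\lambda,\beta\rangle}$. On any irreducible variety $Y$ we write $\II=\IC_Y[-\dim Y]$, so that $\II=\C$ on the smooth locus. We use the following known facts.

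\begin{theorem}[\cite{FM,FFKM,BFGM}]
\leavevmode
\begin{enumerate}
\item[(Q1)] The variety $Q_d$ is irreducible of dimension $\nu+2|d|$. The quasimaps of type $\{\gamma_1,\dots,\gamma_m\}$ form a smooth irreducible stratum of codimension $\sum_k(2|\gamma_k|-1)$.
\item[(Q2)] The group $\check U^-$ acts freely on the open set of quasimaps which generically lie in the open cell. Let $Z^d$ be the quotient. Let $\pi(u)$ be the $\Gamma$-valued divisor given by the zeros of the highest weight coordinates of the $u_i$. Gluing defines an \'etale map
\[
\{(u',u'')\in Z^\gamma\times Z^\delta\mid \pi(u')\cap\pi(u'')=\emptyset\}\longrightarrow Z^{\gamma+\delta}.
\]
The glued quasimap agrees with $u'$ away from $\pi(u'')$, and with $u''$ away from $\pi(u')$, up to regular $\check U^-$-valued functions. Gluing is associative, commutative, $\check T\times\PGL_2$-equivariant, and compatible with adding defects.
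\item[(Q3)] The stalk of $\II$ at a quasimap of type $\{\gamma_1,\dots,\gamma_m\}$ has Poincar\'e polynomial $\prod_k\sum_{\kappa\vdash\gamma_k}t^{2(|\gamma_k|-\#\kappa)}$.
\end{enumerate}
\end{theorem}

In particular, the stalk in (Q3) lies in degrees at most $2\sum_k(|\gamma_k|-1)$.

Let $\C^*\subset\PGL_2$ be the torus fixing $0$ and $\infty$, and put $\hbar=c_1(T_0C)$. We set
\[
\GG=\check G\times\C^*,\qquad R=H^*_\GG(\mathrm{pt}),\qquad A=H^*_\GG(X)=\Sym(\ft)[\hbar].
\]
The $\C^*$-fixed components of $Q_d$ are copies $X_{\gamma,\delta}$ of $X$, where $\gamma+\delta=d$. They consist of the constant maps with defect $\gamma$ at $0$ and $\delta$ at $\infty$. Put
\[
S_\gamma=H^*_\GG(X_{\gamma,0},i^*\II),\qquad
S^!_\gamma=H^*_\GG(X_{\gamma,0},i^!\II),\qquad
\bar S_\delta=H^*_\GG(X_{0,\delta},i^*\II),
\]
where $i$ denotes the inclusion. Equivariant cohomology on $X_{\gamma,\delta}$ is the $\check T\times\C^*$-equivariant stalk at its base point. By (Q3) and duality, $S_\gamma$ and $S_\gamma^!$ are free over $A$, with bases indexed by $\kappa\vdash\gamma$ in the respective degrees
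\begin{equation}\label{eq:degrees}
2(|\gamma|-\#\kappa)\qquad\text{and}\qquad 2(|\gamma|+\#\kappa).
\end{equation}
The localization theorem then shows that $S_\gamma^!\to S_\gamma$ is injective, and (Q2) gives
\begin{equation}\label{eq:Kunneth}
H^*_\GG(X_{\gamma,\delta},i^*\II)=S_\gamma\otimes_A\bar S_\delta.
\end{equation}
The involution $z\mapsto1/z$ induces a map $a\mapsto\bar a$ on equivariant cohomology. It sends $\hbar$ to $-\hbar$ and exchanges the two factors in \eqref{eq:Kunneth}. Since $\PGL_2$ is connected, it acts trivially on $IH^*_{\check G}(Q_d)$.

Let $Q_d^\gamma$ be the locus where the defect at $0$ equals $\gamma$. Fix a total order $\prec$ on $\Gamma$ refining the comparison of heights. Let $O_\gamma$ be the union of the $Q_d^{\gamma'}$ with $\gamma'\prec\gamma$. Both $O_\gamma$ and $O_\gamma\cup Q_d^\gamma$ are open.

\begin{lemma}\label{lem:filtration}
For $\gamma+\delta=d$ there is an exact sequence
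\[
0\to S_\gamma^!\otimes_A\bar S_\delta\to IH^*_\GG(O_\gamma\cup Q_d^\gamma)\to IH^*_\GG(O_\gamma)\to0.
\]
The first map followed by restriction to $X_{\gamma,\delta}$ is the inclusion into $S_\gamma\otimes_A\bar S_\delta$.
\end{lemma}

\begin{proof}
The rotation contracts $Q_d^\gamma\cong Q_\delta^0$ onto $X_{\gamma,\delta}$, since $u(tz)$ tends to $u(0)$ as $t\to0$. Hence $H^*_\GG(Q_d^\gamma,i^!\II)$ is the equivariant stalk of $i^!\II$ at the base point of $X_{\gamma,\delta}$. Near this point, (Q2) identifies $Q_d^\gamma$ with $\{\mathrm{pt}\}\times Z^\delta\subset Z^\gamma\times Z^\delta$ modulo $\check U^-$. The stalk is therefore $S^!_\gamma\otimes_A\bar S_\delta$. These groups lie in even degrees, so by induction the long exact sequences break into short ones.
\end{proof}

We record three consequences. The module $IH^*_\GG(Q_d)$ is free over $R$, so it specializes to $IH^*_{\check G}(Q_d)$ and to $IH^*(Q_d)$. A class on $O_\gamma$ is zero if it vanishes on all fixed components in $O_\gamma$. Finally, $IH^*_\GG(Q_d)$ surjects onto $\bar S_d$, and by symmetry onto $S_d$.

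\section{The main theorem}\label{sec:main}

A \emph{family} is an element $a=(a_d)$ of $\bigoplus_k\prod_{d\in\Gamma}IH^k_\GG(Q_d)$. Its \emph{germs} are the restrictions $a\langle\gamma\rangle\in S_\gamma$ of $a_\gamma$ to $X_{\gamma,0}$. Let $\one$ be the family of unit classes.

\begin{definition}
A family $a$ is \emph{local} if $a_{\gamma+\delta}|_{X_{\gamma,\delta}}=a\langle\gamma\rangle\otimes1$ for all $\gamma,\delta$. The \emph{product} of two local families $a,b$ is the family $a*b$, if it exists, such that
\[
(a*b)_{\gamma+\delta}|_{X_{\gamma,\delta}}=a\langle\gamma\rangle\otimes\overline{b\langle\delta\rangle}\qquad\text{for all }\gamma,\delta.
\]
\end{definition}

There is at most one such family by Lemma~\ref{lem:filtration}.

\begin{definition}
Let $H$ be a Hessenberg space. Start from $\C[\dim Q_d]$ on $M_d$ and extend across the strata one at a time, in order of increasing codimension. Use $j_{!*}$ if the type of the stratum contains an element of $\Phi_H$, and use ${}^p\mathcal H^0Rj_*$ otherwise. We denote the resulting perverse sheaf by $\cP^H$ and put
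\[
IH^k(Q_d;H)=H^{k-\dim Q_d}(Q_d,\cP^H).
\]
\end{definition}

This is Deligne's construction for the perversity in the introduction. Both extension functors preserve injections, so $\IC\subset\cP^H$. By construction, $\cP^H$ has no nonzero subobject supported on $Q_d\setminus M_d$.

\begin{definition}
We define $QH^*(X;H)$ and $QH^*_{\check G}(X;H)$ to be the images of the space of local families in $\prod_dIH^*(Q_d;H)$ and $\prod_dIH^*_{\check G}(Q_d;H)$, respectively.
\end{definition}

Put $\xi_\lambda=c_1(L_\lambda|_{\{0\}\times Q_d})$, extended linearly to $\lambda\in\ft$.

\begin{theorem}\label{thm:main}
The product of any two local families exists. For every Hessenberg space $H$ it induces commutative and associative products on $QH^*(X;H)$ and $QH^*_{\check G}(X;H)$. Moreover, the following hold.
\begin{enumerate}
\item There are isomorphisms of graded rings
\[
\C[\ZZ(N,H)_e]\cong QH^*(X;H),\qquad
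\C[(N+\fb^-)\cap H]\cong QH^*_{\check G}(X;H),
\]
compatible with the maps from the case $H=\fg$. They send $x_\lambda$ to $\xi_\lambda\one$.
\item The second isomorphism sends $\tilde I_k$ to the equivariant parameter $I_k$. Hence the specialization of $QH^*_{\check G}(X;H)$ at $s\in\ft$ is $\C[\ZZ(N+s,H)_e]$.
\item The ring $QH^*(X;H)$ is free over $\Lambda_H=\C[q_\beta\mid\beta\in\Phi_H]$ with basis $\{\sigma_w(x)\}_{w\in W}$, and its quotient by the $q_\beta$ is $H^*(X)$.
\item For $d\ge\beta$, the component of $q_\beta$ in $IH^{2|\beta|+2}(Q_d)$ is nonzero. It spans the space of classes of this degree supported on the quasimaps with defect at least $\beta$ at $0$.
\end{enumerate}
\end{theorem}

This contains Theorem~\ref{thm:intro}. The proof is completed in Section~\ref{sec:proof}.

\section{Boundary operators}\label{sec:operators}

In this section we construct operators which add or remove a defect, following the idea of \cite{FFKM}. Their relations all come from one estimate.

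\begin{lemma}\label{lem:estimate}
Let $\pr_k\colon Y\to Y_k$ for $k=1,2$ be morphisms to irreducible varieties, and let $i\colon S\to Y$ be a locally closed embedding. Suppose that $i^*\pr_k^*\II$ lies in degrees at most $2s_k$. Then $i^!\RHom(\pr_1^*\II,\pr_2^!\II)$ lies in degrees at least $2(\dim Y_2-\dim S-s_1-s_2)$.
\end{lemma}

\begin{proof}
The complex is $\RHom(i^*\pr_1^*\II,i^!\pr_2^!\II)$. Its second argument is the Verdier dual of $i^*\pr_2^*\II[2\dim Y_2]$, and so lies in degrees at least $2(\dim Y_2-\dim S-s_2)$.
\end{proof}

We partition $C^k\times Q_d$ according to the following data of a point $(p_1,\dots,p_k,u)$: the total defect $\gamma$ of $u$, the number $k'$ of distinct marked points, the number $m'$ of these at which $u$ has a defect, and the number $m$ of other defect points. By (Q1), such a piece has dimension
\begin{equation}\label{eq:dim}
\nu+2|d|-2|\gamma|+m+k'.
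\end{equation}
Refining the partition to a stratification only improves the estimate of Lemma~\ref{lem:estimate}.

For nonzero $\beta_1,\dots,\beta_k\in\Gamma$ with sum $\beta$, consider the finite map
\[
\mathsf a\colon C^k\times Q_d\to Q_{d+\beta},\qquad (p_1,\dots,p_k,u)\mapsto u+\textstyle\sum_j\beta_jp_j.
\]
At a point with $m'=0$ we may translate by $\check G$ so that every $u(p_j)$ lies in the open cell. Then (Q2) identifies $\mathsf a$, locally and modulo $\check U^-$, with the product of its case $d=0$ and the identity of $Z^d$. We call this \emph{reduction to $d=0$}.

\begin{lemma}\label{lem:extension}
The complex $\KK=\RHom(\II,\mathsf a^!\II)[2|\beta|]$ lies in nonnegative degrees. Sections of $\mathcal H^0(\KK)$ over an open set extend uniquely from its intersection with $C^k\times M_d$.
\end{lemma}

\begin{proof}
By (Q3) we may take $s_1=|\gamma|-m-m'$ and $s_2=|\gamma|+|\beta|-m-k'$. Lemma~\ref{lem:estimate} and \eqref{eq:dim} show that $i^!\KK$ lies in degrees at least $2(m+m')$. This is at least $2$ outside $C^k\times M_d$.
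\end{proof}

Thus morphisms $\II[-2|\beta|]\to\mathsf a^!\II$ form a sheaf, and the global ones are automatically equivariant for $\check G\times\PGL_2$.

Take $k=1$. By reduction to $d=0$, the sheaf $\mathcal H^0(\KK)$ is locally constant on $C\times M_d$. Its fiber is dual to the stalk of $\II$ in degree $2|\beta|-2$ at a point of type $\{\beta\}$. By (Q3), its rank is one if $\beta$ is a root and zero otherwise.

Let $\beta$ be a positive root. For $d=0$ the space $C\times X$ is simply connected, and we choose a nonzero section. For a simple root $\alpha_i$ we choose the Gysin map. This makes sense because $Q_{\alpha_i}$ is a $\PP^3$-bundle over $\check G/\check P_i$, with $\check P_i$ the minimal parabolic subgroup, and $C\times X$ is a smooth divisor in it. For general $d$, (Q2) transports the section to the dense Zariski open subset $\{p\notin\pi(u)\}$ of the smooth variety $C\times M_d$. It extends to $C\times M_d$, and then to $C\times Q_d$ by Lemma~\ref{lem:extension}. We obtain morphisms
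\[
\psi_\beta\colon\II_{C\times Q_d}[-2|\beta|]\longrightarrow\mathsf a^!\II_{Q_{d+\beta}}.
\]

These morphisms are \emph{compatible with gluing}: in a chart (Q2), with the defect added to the first factor, $\psi_\beta$ becomes $\psi_\beta\boxtimes\mathrm{id}$. Indeed, by associativity this holds where $u',u''$ are maps and $p,\pi(u'),\pi(u'')$ are disjoint. It then holds everywhere by the same two extension steps.

For $\eta\in H^*_{\C^*}(C)$ we get an operator
\[
\Psi_\beta(\eta)\colon IH^*_\GG(Q_d)\to IH^*_\GG(Q_{d+\beta}),\qquad v\mapsto\psi_\beta(\eta\otimes v).
\]
Put $E_\beta=\Psi_\beta([0])$ and $D_\beta=\Psi_\beta(1)$. Their degrees are $2|\beta|+2$ and $2|\beta|$.

\begin{proposition}\label{prop:EE}
For $\alpha,\beta\in\Phi^+$ there is a constant $c_{\alpha\beta}$ such that
\[
[\Psi_\alpha(\eta),\Psi_\beta(\eta')]=c_{\alpha\beta}\Psi_{\alpha+\beta}(\eta\eta').
\]
The right hand side is understood to be zero if $\alpha+\beta$ is not a root.
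\end{proposition}

\begin{proof}
The two composites of $\psi_\alpha$ and $\psi_\beta$ are sections of $\mathcal H^0(\KK)$ for the sequence $(\alpha,\beta)$. Where $p_1\ne p_2$ and $u$ is a map, both equal $\psi_\alpha\boxtimes\psi_\beta\boxtimes\mathrm{id}$ in a gluing chart. By Lemma~\ref{lem:extension}, their difference is supported on $\{p_1=p_2\}$. The $!$-restriction of $\KK$ to this locus is the complex $\KK$ for the one-term sequence $(\alpha+\beta)$. The difference is therefore a multiple of restriction to the diagonal followed by $\psi_{\alpha+\beta}$. Reduction to $d=0$ shows that the multiple does not depend on $d$.
\end{proof}

Let $\varphi_i\colon\mathsf a^*\II_{Q_{d+\alpha_i}}\to\II_{C\times Q_d}$ be the Verdier dual of $\psi_{\alpha_i}$. Generically it is the ordinary restriction map. Following it by restriction to $\{0\}\times Q_d$, we get an operator $F_i\colon IH^*_\GG(Q_{d+\alpha_i})\to IH^*_\GG(Q_d)$ with $F_i1=1$.

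\begin{proposition}\label{prop:FE}
We have $[F_j,E_{\alpha_i}]=\delta_{ij}\,\hbar\,(\xi_{\alpha_i^\vee}+\hbar)$.
\end{proposition}

\begin{proof}
Let $Y$ be the fiber product of $Y_1=C\times Q_d$ and $Y_2=C\times Q_{d+\alpha_i-\alpha_j}$ over $Q_{d+\alpha_i}$. It contains $Y'=C^2\times Q_{d-\alpha_j}$, whose point $(p,p',u)$ maps to $(p,u+\alpha_jp')\in Y_1$ and $(p',u+\alpha_ip)\in Y_2$. If $i\ne j$, then $Y=Y'$. If $i=j$, then $Y=Y'\cup\Delta$, where $\Delta\cong C\times Q_d$ is the diagonal.

Put $\KK'=\RHom(\pr_1^*\II,\pr_2^!\II)$. The composites $\varphi_j\psi_{\alpha_i}$ and $\psi_{\alpha_i}\varphi_j$ define elements of $H^2_\GG(Y,\KK')$, the second supported on $Y'$. When $i=j$, multiplication by $c_1(L_{\alpha_i^\vee}\otimes T_C)$ defines an element $\epsilon$ supported on $\Delta$. Since $[0]^2=\hbar[0]$, it suffices to prove
\begin{equation}\label{eq:correspondence}
\varphi_j\psi_{\alpha_i}-\psi_{\alpha_i}\varphi_j=\delta_{ij}\epsilon.
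\end{equation}

\smallskip
\noindent\textbf{Claim 1.} It suffices to check \eqref{eq:correspondence} on the disjoint open sets
\[
V'=\{p\ne p',\ u\text{ is a map}\}\subset Y',\qquad
V=\{u\text{ has no defect at }p\}\subset\Delta.
\]

On a piece of $Y'$ with $k'=2$ we can take $s_1+s_2=2|\gamma|-2m-m'$. Lemma~\ref{lem:estimate} then gives the bound $2(1+m+m')$. If $k'=1$, we take $s_1=s_2=|\gamma|-m$ and get $2(2+m)$. On a piece of $\Delta\setminus V$ we take $s_1=s_2=|\gamma|-m-1$ and again get $2(2+m)$. Thus the cohomology of $\KK'$ with support in $Y\setminus(V\cup V')$ vanishes in degrees less than $4$. This proves Claim~1.

Along $V'$, (Q2) shows that $Q_{d+\alpha_i}$ is smooth and that the two branches $Y_1,Y_2$ meet transversally. The two composites agree there by base change.

Now let $i=j$. Along $V$, reduction to $d=0$ shows that $\mathsf a$ is locally the inclusion of a smooth divisor times an identity map. Hence it has a normal line bundle $\mathcal N$. By Lemma~\ref{lem:extension}, $\psi_{\alpha_i}$ is multiplication by the Thom class on $V$. The left hand side of \eqref{eq:correspondence} is therefore multiplication by $c_1(\mathcal N)$ on $V$.

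\smallskip
\noindent\textbf{Claim 2.} We have $c_1(\mathcal N)=c_1(L_{\alpha_i^\vee}\otimes T_C)$.

Consider the open set of $(p,v)\in C\times Q_{d+\alpha_i}$ with $v_k(p)\ne0$ for all $k\ne i$. These values define a map to $\check G/\check P_i$. Write $X=\PP(\mathcal E)$ over $\check G/\check P_i$, with $\mathcal E\subset V_i\otimes\mathcal O$ of rank two. Then $v_i(p)$ is a section of $\mathcal E\otimes L_{\omega_i}$, where $\omega_i$ is the fundamental weight. The graph $\{(p,u+\alpha_ip)\}$ of $V$ is locally its transverse zero locus. This is clear for $d=0$, and follows in general from (Q2).

The normal bundle of the graph is thus $\mathcal E\otimes L_{\omega_i}$, which pulls back to $\mathcal E\otimes L_{\omega_i}\otimes T_C$ on $V$. By the relative Euler sequence, its first Chern class is $c_1(L_{\alpha_i^\vee})+2c_1(T_C)$. This normal bundle is also an extension of $\mathcal N$ by $T_C$. Claim~2 follows, and so does \eqref{eq:correspondence}.
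\end{proof}

The operators $E_\beta$ and $F_i$ come from morphisms of complexes along the closed embeddings $u\mapsto u+\beta\cdot0$. They therefore act $A$-linearly on $M=\bigoplus_\gamma S_\gamma$. Since $IH^*_\GG(Q_\gamma)\to S_\gamma$ is surjective, their commutation relations hold on $M$. Compatibility with gluing shows that restriction to the fixed components turns $E_\beta$ into
\begin{equation}\label{eq:locality}
E_\beta\otimes1\colon S_\gamma\otimes_A\bar S_\delta\to S_{\gamma+\beta}\otimes_A\bar S_\delta.
\end{equation}
Classes in the image of $E_\beta$ vanish on $X_{\gamma',\delta}$ unless $\gamma'\ge\beta$. Similarly, $\xi_\lambda$ acts on $S_\gamma\otimes_A\bar S_\delta$ by $\lambda+\langle\lambda,\gamma\rangle\hbar$, which does not depend on $\delta$. In particular,
\begin{equation}\label{eq:relations}
[\xi_\lambda,E_\beta]=\hbar\langle\lambda,\beta\rangle E_\beta,\qquad
[E_\alpha,E_\beta]=\hbar c_{\alpha\beta}E_{\alpha+\beta}.
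\end{equation}

\section{Local families}\label{sec:local}

In this section we determine all local families and their products. Let $\mathbb K$ be the fraction field of $A$, let $v_0=1\in S_0$, and let $\rho$ be half the sum of the positive roots.

\begin{proposition}[cf.\ \cite{Bra}]\label{prop:Verma}
The assignments
\[
e_{\alpha_i}\mapsto E_{\alpha_i}/\hbar,\qquad f_{\alpha_i}\mapsto-F_i/\hbar,\qquad
\lambda\mapsto\xi_\lambda/\hbar+\langle\lambda,\rho\rangle
\]
make $M\otimes_A\mathbb K$ a Verma module for $\fg$ with lowest weight vector $v_0$. After rescaling $\psi_\beta$ for nonsimple $\beta$, each $e_\beta$ acts as $E_\beta/\hbar$, and $[e_\alpha,e_\beta]=c_{\alpha\beta}e_{\alpha+\beta}$.
\end{proposition}

\begin{proof}
All Chevalley relations other than the Serre relations hold by Section~\ref{sec:operators}. The submodule generated by $v_0$ therefore surjects onto the irreducible $\fg$-module of lowest weight $\mu$, where $\mu(\lambda)=\lambda/\hbar+\langle\lambda,\rho\rangle$. No $\mu(\beta^\vee)$ is an integer, so this irreducible module is the Verma module. By \eqref{eq:degrees}, its weight spaces have the same dimensions as the spaces $S_\gamma\otimes_A\mathbb K$. This proves the first assertion.

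The nilradical of $\fb$ acts faithfully on the Verma module, and every nonsimple positive root is the sum of a positive root and a simple root. The second assertion follows from \eqref{eq:relations} by induction on the height.
\end{proof}

We use this normalization from now on. Fix an order on $\Phi^+$, and let $E^\kappa$ be the ordered product of the $E_\beta$ for $\beta\in\kappa$. For each $\delta$, choose homogeneous classes $b_{\delta,k}\in IH^*_\GG(Q_\delta)$ whose restrictions form an $R$-basis of $\bar S_\delta$. For $\delta=0$ we choose the $\sigma_w$.

\begin{proposition}\label{prop:basis}
The elements $E^\kappa v_0$ with $\kappa\vdash\gamma$ form an $A$-basis of $S_\gamma^!$. The elements $E^\kappa b_{\delta,k}$ with $\kappa\vdash d-\delta$ form an $R$-basis of $IH^*_\GG(Q_d)$.
\end{proposition}

\begin{proof}
By \eqref{eq:locality}, the class $E^\kappa1\in IH^*_\GG(Q_\gamma)$ vanishes on every fixed component except $X_{\gamma,0}$. Lemma~\ref{lem:filtration} gives $E^\kappa v_0\in S^!_\gamma$. These elements are linearly independent by Proposition~\ref{prop:Verma}. By \eqref{eq:degrees}, their degrees are those of a homogeneous basis of $S_\gamma^!$. The transition determinant is thus nonzero of degree zero, which proves the first assertion.

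In the same way, $E^\kappa b_{\delta,k}$ vanishes on $O_\gamma$ for $\gamma=d-\delta$, and it restricts to $E^\kappa v_0\otimes b_{\delta,k}$ on $X_{\gamma,\delta}$. These restrictions form an $R$-basis of $S^!_\gamma\otimes_A\bar S_\delta$. We conclude by Lemma~\ref{lem:filtration}.
\end{proof}

Let $\mathcal U$ be the algebra of operators on families generated by $\hbar$, the $\xi_\lambda$, and the $E_\beta$. Here $(E_\beta a)_d=E_\beta a_{d-\beta}$.

\begin{proposition}\label{prop:local}
The local families are exactly the families $y\one$ with $y\in\mathcal U$. If $a=y\one$ and $b$ is local, then $a*b$ exists and equals $y\bar b$.
\end{proposition}

\begin{proof}
By \eqref{eq:locality} and the sentences following it, $\mathcal U$ acts on restrictions to fixed components through the first tensor factor. So $y\one$ is local. The family $\bar b$ restricts to $1\otimes\overline{b\langle\delta\rangle}$ on $X_{\gamma,\delta}$. Hence $y\bar b$ restricts to $a\langle\gamma\rangle\otimes\overline{b\langle\delta\rangle}$, as required.

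Conversely, let $a\ne0$ be local of degree $2k$, and let $\gamma$ be the first element with $a\langle\gamma\rangle\ne0$. Then $a_\gamma$ vanishes on every fixed component except $X_{\gamma,0}$, so $a\langle\gamma\rangle\in S^!_\gamma$. Write $a\langle\gamma\rangle=\sum_\kappa g_\kappa E^\kappa v_0$ with $g_\kappa\in A$, and subtract $\sum_\kappa E^\kappa g_\kappa(\xi,\hbar)\one$ from $a$. The result is local, and its germs vanish up to and including $\gamma$. For $|\gamma|>k$ the module $S_\gamma^!$ is zero in degree $2k$. The procedure therefore ends after finitely many steps.
\end{proof}

\begin{proposition}\label{prop:center}
For each $k$ we have $I_k\one\equiv\tilde I_k(\xi,E)\one$ modulo $\hbar$.
\end{proposition}

\begin{proof}
Let $n_k$ be the polynomial degree of $I_k$. Let $z_k$ be the central element of $U(\fg)$ with Harish-Chandra image $I_k$. It acts on the Verma module by $I_k(\mu-\rho)$, so $\hbar^{n_k}z_k$ acts by the scalar $I_k\in A$.

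Apply this operator to the germs of $\one$, viewed in $\prod_\gamma S_\gamma\otimes_A\mathbb K$. Since $F_i1=1$, the element $\hbar f_\beta$ acts on this vector by $-1$ if $\beta$ is simple and by $0$ otherwise. In both cases the value is $(f_\beta,N)$. Write $z_k$ in a PBW basis with the $f_\beta$ on the right. We find $y\in\mathcal U$ such that $y\one$ and $I_k\one$ have the same germs. Modulo $\hbar$, the element $y$ is the symbol of $z_k$ restricted to $N+\fb^-$, which is $\tilde I_k$. Both families are local, so they are equal.
\end{proof}

\section{Changing the perversity}\label{sec:perversity}

In this section $K$ is either the trivial group or $\check G$. Put
\[
R_K=H_K^*(\mathrm{pt}),\qquad \HH=\bigoplus_dIH^*_K(Q_d),\qquad \Lambda=\C[q_\beta\mid\beta\in\Phi^+].
\]
By \eqref{eq:relations}, the operators $\xi_\lambda$ and $E_\beta$ commute on $\HH$. We first determine which classes vanish when the perversity is changed. We then construct an integral which detects the surviving local families.

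Let $\partial_\beta\subset Q_d$ be the closure of the stratum of type $\{\beta\}$. The map $\mathsf a\colon C\times Q_{d-\beta}\to\partial_\beta$ is finite and birational. Thus $\psi_\beta$ is an element of $\Ext^1(\IC_{\partial_\beta},\IC)$.

\begin{lemma}\label{lem:Ext}
Let $L$ be a simple perverse sheaf supported on $Q_d\setminus M_d$. If $\Ext^1(L,\IC)\ne0$, then $L=\IC_{\partial_\beta}$ for a positive root $\beta$, and the group is spanned by $\psi_\beta$. The same holds on every open union of strata.
\end{lemma}

\begin{proof}
Let $i\colon Y\to Q_d$ be the support of $L$, and let $c$ be its codimension. The group equals $\Hom(L,{}^p\mathcal H^1i^!\IC)$, and a nonzero morphism is nonzero at the generic point of $Y$. By duality, $\II$ has a nonzero stalk there in degree $c-1$. Suppose that this point has total defect $\gamma$, supported at $m\ge1$ points. By (Q1) and (Q3),
\[
2|\gamma|-m-1\le c-1\le2|\gamma|-2m.
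\]
Hence $m=1$ and $Y=\partial_\gamma$, and (Q3) forces $\gamma$ to be a root. The relevant local system has rank one and is trivialized by $\psi_\gamma$.
\end{proof}

\begin{proposition}\label{prop:kernel}
The kernel of $\HH\to\bigoplus_dIH^*_K(Q_d;H)$ is
\[
\mathbf J_H=\sum_{\beta\notin\Phi_H}(E_\beta\HH+D_\beta\HH).
\]
\end{proposition}

\begin{proof}
Put $n_d=\dim Q_d$. The construction of $\cP^H$ takes place in Saito's category of mixed Hodge modules \cite{Sai} and produces weights at least $n_d$. There is no subobject on the boundary, so $W_{n_d}\cP^H=\IC$. Let $\mathcal G=W_{n_d+1}\cP^H/\IC$, which is semisimple. For $L$ simple and supported on the boundary, the map $\Hom(L,\mathcal G)\to\Ext^1(L,\IC)$ is injective. By Lemma~\ref{lem:Ext}, $\mathcal G$ is a direct sum of distinct sheaves $\IC_{\partial_\beta}$, attached to $\IC$ by the classes $\psi_\beta$. We claim that a root $\beta\le d$ occurs exactly when $\beta\notin\Phi_H$.

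By Lemma~\ref{lem:Ext}, the two extensions of $\IC$ across a stratum agree unless its type is a single root. Induction over the strata gives $\cP^H=\IC$ outside $\bigcup_{\beta'\notin\Phi_H}\partial_{\beta'}$, where $\beta'$ runs over positive roots. In particular, $\cP^\fg=\IC$. If $\beta\in\Phi_H$, the stratum of type $\{\beta\}$ avoids this union because $\Phi_H$ is a lower ideal. So $\beta$ does not occur.

Suppose that $\beta\notin\Phi_H$, and let $\mathcal F$ be the extension of $\IC_{\partial_\beta}$ by $\IC$ with class $\psi_\beta$. We show that $\mathcal F\subset\cP^H$, one stratum at a time. Before the stratum of type $\{\beta\}$ is reached, $\mathcal F=\IC$. The extension is nonsplit near that stratum, so $\mathcal F$ has no subobject supported there. Hence it embeds in ${}^p\mathcal H^0Rj_*$ of its restriction, which is the functor used at this step. At every later step, $\mathcal F$ is the intermediate extension of its restriction. This proves the claim.

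The required kernel is the image of $H^{k-1}_K(\cP^H/\IC)\to H^k_K(\IC)$. Since $Q_d$ is projective, the target is pure of weight $n_d+k$, whereas $H^{k-1}_K(\cP^H/W_{n_d+1}\cP^H)$ has weights greater than $n_d+k$. For $K=\check G$, these statements follow by passing to $\check T$ and approximating its classifying space by products of projective spaces. By strictness, the image equals the image of $H_K^{k-1}(\mathcal G)$. The latter is the part of $\mathbf J_H$ on $Q_d$, because $1$ and $[0]$ span $H^*(C)$.
\end{proof}

Let $q_\beta$ act on $\HH$ by $E_\beta$. By Proposition~\ref{prop:basis}, $\HH$ is free over $R_K\otimes\Lambda$ with basis $\{b_{\delta,k}\}$.

\begin{definition}
The \emph{integral} $\tau\colon\HH\to R_K\otimes\Lambda$ takes the coefficient of the basis element $\sigma_{w_0}\in H_K^*(Q_0)$.
\end{definition}

On $H^*_K(Q_0)$ it is $\int_X$. Let $\ad_\beta$ be the $R_K$-linear derivation of $R_K\otimes\Lambda$ with $\ad_\beta(q_\alpha)=c_{\beta\alpha}q_{\alpha+\beta}$.

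\begin{proposition}\label{prop:integral}
The integral does not depend on the choice of the $b_{\delta,k}$, and $\tau D_\beta=\ad_\beta\tau$. Consequently $\tau(\mathbf J_H)$ lies in the ideal $(q_\beta\mid\beta\notin\Phi_H)$.
\end{proposition}

\begin{proof}
Say that a class in $IH_K^{2j}(Q_d)$ has \emph{curve degree} $d$ and \emph{level} $j-|d|$. Give $q_\beta$ curve degree $\beta$ and level $1$, and give $R_K^{2j}$ curve degree $0$ and level $j$. In $R_K\otimes\Lambda$, only the constants have level at most $0$. By \eqref{eq:degrees}, the levels of the $b_{\delta,k}$ are the numbers $\ell(w)-\#\kappa$ with $\kappa\vdash\delta$. All are less than $\nu$, except that of $\sigma_{w_0}$. Hence $\tau$ is the unique $R_K\otimes\Lambda$-linear map which lowers the level by $\nu$ and extends $\int_X$.

Proposition~\ref{prop:EE} gives $[D_\beta,E_\alpha]=c_{\beta\alpha}E_{\alpha+\beta}$. It follows that $\tau D_\beta-\ad_\beta\tau$ is $R_K\otimes\Lambda$-linear. This map lowers the level by $\nu$ and raises the curve degree by $\beta$. It sends each $b_{\delta,k}$ to an element of level at most $0$ and nonzero curve degree, so it vanishes.

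Finally, if $\beta\notin\Phi_H$ and $\alpha+\beta$ is a root, then $\alpha+\beta\notin\Phi_H$. So the image of $\ad_\beta$ lies in the stated ideal.
\end{proof}

\begin{remark}
We have $\tau(D_\beta E_\alpha\sigma_{w_0})=c_{\beta\alpha}q_{\alpha+\beta}$. Thus the last assertion of Proposition~\ref{prop:integral} fails for every set of roots which is not of the form $\Phi_H$. In this sense the geometry of $Q_d$ singles out the Hessenberg spaces.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Products exist by Proposition~\ref{prop:local}. For $K$ trivial or $\check G$, define
\[
\Theta\colon\C[x,q]\to\prod_dIH_K^*(Q_d),\qquad f\mapsto f(\xi,E)\one.
\]
By the same proposition, its image is the image of the local families. Let $a=y\one$ and $b$ be local, with images $\Theta(f)$ and $\Theta(g)$. The families $b$ and $\bar b$ have the same image, so $a*b=y\bar b$ has image
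\[
y\,g(\xi,E)\one=g(\xi,E)\,y\one=\Theta(fg).
\]
Let $\Theta_H$ be the composite of $\Theta$ with the map to $\prod_dIH_K^*(Q_d;H)$. Let $\mathfrak a\subset\C[x,q]$ be the ideal generated by the $q_\beta$ with $\beta\notin\Phi_H$, together with the $\tilde I_k$ if $K$ is trivial. We claim that $\ker\Theta_H=\mathfrak a$.

Proposition~\ref{prop:center} gives $\Theta(\tilde I_kf)=I_k\Theta(f)$. Together with Proposition~\ref{prop:kernel}, this shows that $\mathfrak a\subset\ker\Theta_H$. For the converse, by Proposition~\ref{prop:presentation}, it suffices to prove the following: if $g_w\in R_K\otimes\Lambda_H$ and every component of
\[
a=\sum_{w\in W}g_w(E)\sigma_w(\xi)\one
\]
lies in $\mathbf J_H$, then all $g_w$ are zero.

Suppose otherwise. Choose $d$ minimal such that some $g_w$ has a nonzero part $g_{w,d}$ of curve degree $d$. Then $a_d=\sum_wg_{w,d}(E)\sigma_w$ with $\sigma_w\in H_K^*(Q_0)$. Let $\{\sigma_v^*\}$ be the Poincar\'e dual basis. By Proposition~\ref{prop:kernel}, $\mathbf J_H$ is stable under multiplication by ordinary cohomology classes. Hence $\sigma_v^*(\xi)a_d\in\mathbf J_H$, and Proposition~\ref{prop:integral} gives
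\[
g_{v,d}=\tau(\sigma_v^*(\xi)a_d)\in(q_\beta\mid\beta\notin\Phi_H).
\]
As $g_{v,d}\in R_K\otimes\Lambda_H$, it is zero for every $v$. This is a contradiction.

Thus $\Theta_H$ identifies $\C[x,q]/\mathfrak a$ with $QH_K^*(X;H)$ and carries multiplication to $*$. In particular, $*$ is well defined, commutative, and associative. Statements (1) and (2) now follow from Proposition~\ref{prop:presentation}, and the linear independence just proved gives (3).

For (4), the class $E_\beta1$ is nonzero by the second assertion of Proposition~\ref{prop:basis}, since $1$ may be taken among the $b_{d-\beta,k}$. It is supported on the union of the $Q_d^\gamma$ with $\gamma\ge\beta$. By the proof of Lemma~\ref{lem:filtration} and \eqref{eq:degrees}, $H^*(Q_d^\gamma,i^!\II)$ vanishes below degree $2|\gamma|+2$. For $\gamma=\beta$ it is one-dimensional in that degree. This proves the uniqueness.
\end{proof}

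\begin{proof}[Proof of Corollary~\ref{cor:intro}]
The map to homology is induced by the canonical morphism from $\II$ to the shifted dualizing complex. By duality, its composite with $\psi_\beta$ is an element of $IH^{2-2|\beta|}(C\times Q_d)$. So the composite vanishes if $\beta$ is not simple. If $\beta$ is simple, it is determined on the smooth locus, and $E_\beta$ corresponds to the ordinary push-forward.

The map therefore factors through $QH^*(X;H_0)$. Let $a$ be a nonzero element of this ring, and choose $d$ as in the preceding proof. For some $v$, the class $\sigma_v^*(\xi)a_d$ is a nonzero multiple of $\prod_iE_{\alpha_i}^{d_i}\sigma_{w_0}$. This last class maps to the class of a point in $H_0(Q_d)$. Hence $a$ has nonzero image.
\end{proof}

\section{A residue formula}

We now take $K$ trivial. By Propositions~\ref{prop:kernel} and~\ref{prop:integral}, the integral induces a map $\tau_H$ from the image of $IH^*(Q_d)$ in $IH^*(Q_d;H)$ to $\Lambda_H$. For $H=H_0$ the only monomial of curve degree $d$ is $q^d=\prod_i q_{\alpha_i}^{d_i}$, and the last proof shows that $\tau_{H_0}=q^d\int_{Q_d}$. For $a\in QH^*(X;H)$ we put
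\[
\langle a\rangle=\sum_d\tau_H(a_d)\in\Lambda_H.
\]
The sum is finite for degree reasons. Let $J\in\C[x,q]$ be the Jacobian determinant of $\tilde I_1,\dots,\tilde I_l$ with respect to the variables $x$, scaled so that $J|_{q=0}=\prod_{\beta>0}x_{\beta^\vee}$.

\begin{theorem}\label{thm:residue}
The pairing $\langle a*b\rangle$ is perfect over $\Lambda_H$. Fix values of the $q_\beta$ for $\beta\in\Phi_H$, and suppose that $\ZZ(N,H)_e$ has $|W|$ distinct points $y$ with these values. At these values we have
\[
\langle a\rangle=\sum_y\frac{a(y)}{J(y)},
\]
where $a$ is regarded as a function by Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
The map $\langle\ \rangle$ is $\Lambda_H$-linear of degree $-2\nu$, and at $q=0$ it is $\int_X$. The Gram determinant in the basis $\{\sigma_w\}$ has degree zero and is nonzero at $q=0$. So the pairing is perfect.

By Theorem~\ref{thm:main}(3), a $\Lambda_H$-linear functional of degree $-2\nu$ is unique up to a scalar. The Grothendieck residue of the finite complete intersection $\Lambda_H[x]/(\tilde I_1,\dots,\tilde I_l)$ is such a functional. Suitably scaled, it takes $fJ$ to the trace of multiplication by $f$ \cite{SS}, and so it is given by the displayed sum on a reduced fiber. Its value on $J$ is $|W|$. Since $\langle J\rangle=\int_Xc_\nu(T_X)=|W|$, the two functionals agree.
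\end{proof}

\section{Type $A$ and Laumon spaces}

Let $G=\PGL_n$, so that $X$ is the variety of complete flags in $\C^n$. We number the simple roots of $G$ starting from the lower right corner and put $\beta_{rs}=\alpha_r+\dots+\alpha_{s-1}$. A Hessenberg function $h$ defines the space $H(h)$ of matrices whose $(i,j)$ entry vanishes for $i>h(j)$. With our numbering, $\beta_{rs}\in\Phi_{H(h)}$ exactly when $r>n-h(n+1-s)$. This is the indexing of \cite{HS}.

Define monic polynomials $P_k(t)=\sum_i(-1)^iE_i^{(k)}t^{k-i}$ by $P_0=1$ and
\begin{equation}\label{eq:recursion}
P_s=(t-x_s)P_{s-1}+\sum_{r<s}(-1)^{s-r+1}q_{rs}P_{r-1}.
\end{equation}
The $E_i^{(k)}$ are the polynomials of \cite{Ful,HS}. Conversely, \eqref{eq:recursion} expresses the $x_s$ and $q_{rs}$ uniquely in terms of the $E_i^{(k)}$.

The Laumon space $\widehat Q_d$ parametrizes flags of sheaves $\cS_1\subset\dots\subset\cS_n=\mathcal O^n$ on $C$, with $\cS_k$ of rank $k$ and degree $-d_k$. By Kuznetsov's theorem \cite{Kuz}, it is a small resolution of $Q_d$. Hence $IH^*(Q_d)=H^*(\widehat Q_d)$. The following statement makes Theorem~\ref{thm:introA} precise.

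\begin{theorem}
The ring $QH^*(X;\fg)$ is the subring of $\prod_dH^*(\widehat Q_d)$ generated under the cup product by the classes $c_i(\cS_k^*|_0)$. The assignment $E_i^{(k)}\mapsto c_i(\cS_k^*|_0)$ sends $q_{rs}$ to a nonzero multiple of $q_{\beta_{rs}}$. For every $h$ it induces an isomorphism
\[
\frac{\C[x_1,\dots,x_n,q_{rs}\mid 1\le r<s\le n]}
{(E_1^{(n)},\dots,E_n^{(n)})+(q_{rs}\mid r\le n-h(n+1-s))}\cong QH^*(X;H(h)).
\]
\end{theorem}

\begin{proof}
A flag of sheaves is determined by its quasimap away from the defects, so gluing lifts to the resolutions. The fiber over the base point of $X_{\gamma,\delta}$ is the product of a fiber at $0$ and a fiber at $\infty$, and \eqref{eq:Kunneth} is the K\"unneth isomorphism. On this product, $\cS_k|_0$ is pulled back from the first factor. Thus polynomials $a,b$ in the equivariant Chern classes are local, and $a*b=a\cup\bar b$. After the rotation is forgotten, this is $a\cup b$.

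Define local families $x_s$ and $q_{rs}$ by \eqref{eq:recursion}. The $x_s$ span the classes $\xi_\lambda\one$. We compute the germ of $q_{rs}$ at $\gamma=\sum\gamma_k\alpha_k$ on the torus fixed flags, which is enough because $S_\gamma$ is free. These flags are
\[
\cS_k=\bigoplus_{j\le k}\mathcal O(-d_{kj}\cdot0),\qquad d_{kj}\ge d_{k+1,j}\ge0,\qquad\sum_jd_{kj}=\gamma_k,
\]
where $\gamma_n=0$. At such a flag, $P_k=\prod_{j\le k}(t-\varepsilon_j-d_{kj}\hbar)$, where $\varepsilon_j\in A$ is the value of $x_j$ on $Q_0$.

Suppose that $\gamma_k=0$ and $k<s$. Then $P_k$ divides $P_m$ for all $m\ge k$. By \eqref{eq:recursion}, it divides $\sum_{r\le k}(-1)^{r}q_{rs}P_{r-1}$, which has smaller degree. So $q_{rs}=0$ for $r\le k$. We conclude that $q_{rs}\langle\gamma\rangle=0$ unless $\gamma\ge\beta_{rs}$.

The family $q_{rs}$ has degree $2|\beta_{rs}|+2$. In this degree $S_\gamma^!$ vanishes for $\gamma>\beta_{rs}$, and it is spanned by $E_{\beta_{rs}}v_0$ for $\gamma=\beta_{rs}$. The procedure in Proposition~\ref{prop:local} therefore gives $q_{rs}=cE_{\beta_{rs}}\one$ for a constant $c$.

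To see that $c\ne0$, take the fixed flag with $d_{kr}=1$ for $r\le k<s$ and all other $d_{kj}$ zero. There $q_{r's}=0$ for $r'<r$, as shown above. Evaluating \eqref{eq:recursion} at $t=\varepsilon_r+\hbar$ gives
\[
0\ne P_s(\varepsilon_r+\hbar)=\pm q_{rs}P_{r-1}(\varepsilon_r+\hbar).
\]

By Theorem~\ref{thm:main}, the Chern classes now generate $QH^*(X;\fg)$. Since $\cS_n$ is trivial, the $E_i^{(n)}$ map to zero for $i\ge1$. The displayed homomorphism is thus well defined and surjective. Over $\Lambda_{H(h)}$, its source is generated by $n!$ elements and its target is free of rank $n!$. Hence it is an isomorphism.
\end{proof}

\begin{example}
Let $n=3$. Over a general quasimap with defect $\alpha_1+\alpha_2$ at $0$, the fiber of $\widehat Q_d\to Q_d$ is $\PP^1$. These lines sweep out a cycle of codimension three. By Theorem~\ref{thm:main}(4), its class is a nonzero multiple of $q_{13}$. The cycle is contracted in $Q_d$, so $q_{13}$ vanishes in the homology of $Q_d$. On the Hessenberg side, $q_{13}=0$ is the equation of the Peterson surface.

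For $H=\fg$, the relations $E_i^{(3)}=0$ give
\[
x_1^3=q_{12}(x_1-x_3)-q_{13}.
\]
Multiplying by the point class $x_1^2x_2$ and integrating, we find $\langle x_1^5x_2\rangle=-q_{13}$. In ordinary quantum cohomology this invariant is zero for degree reasons.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ber} A.~Bertram, \emph{Quantum Schubert calculus}, Adv. Math. \textbf{128} (1997), 289--305.

\bibitem{Bra} A.~Braverman, \emph{Instanton counting via affine Lie algebras I: Equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, CRM Proc. Lecture Notes \textbf{38} (2004), 113--132.

\bibitem{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, and I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002), 381--418.

\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Deformations of local systems and Eisenstein series}, Geom. Funct. Anal. \textbf{17} (2008), 1788--1850.

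\bibitem{Chen} L.~Chen, \emph{Quantum cohomology of flag manifolds}, Adv. Math. \textbf{174} (2003), 1--34.

\bibitem{CF} I.~Ciocan-Fontanine, \emph{Quantum cohomology of flag varieties}, Int. Math. Res. Not. (1995), 263--277.

\bibitem{dMPS} F.~De Mari, C.~Procesi, and M.~Shayman, \emph{Hessenberg varieties}, Trans. Amer. Math. Soc. \textbf{332} (1992), 529--534.

\bibitem{FFFR} B.~Feigin, M.~Finkelberg, I.~Frenkel, and L.~Rybnikov, \emph{Gelfand--Tsetlin algebras and cohomology rings of Laumon spaces}, Selecta Math. \textbf{17} (2011), 337--361.

\bibitem{FFKM} B.~Feigin, M.~Finkelberg, A.~Kuznetsov, and I.~Mirkovi\'c, \emph{Semi-infinite flags II. Local and global intersection cohomology of quasimaps' spaces}, Amer. Math. Soc. Transl. Ser.~2 \textbf{194} (1999), 113--148.

\bibitem{FK} M.~Finkelberg and A.~Kuznetsov, \emph{Global intersection cohomology of quasimaps' spaces}, Int. Math. Res. Not. (1997), 301--328.

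\bibitem{FM} M.~Finkelberg and I.~Mirkovi\'c, \emph{Semi-infinite flags I. Case of global curve $\PP^1$}, Amer. Math. Soc. Transl. Ser.~2 \textbf{194} (1999), 81--112.

\bibitem{Ful} W.~Fulton, \emph{Universal Schubert polynomials}, Duke Math. J. \textbf{96} (1999), 575--594.

\bibitem{Giv} A.~Givental, \emph{Homological geometry I. Projective hypersurfaces}, Selecta Math. \textbf{1} (1995), 325--345.

\bibitem{GK} A.~Givental and B.~Kim, \emph{Quantum cohomology of flag manifolds and Toda lattices}, Comm. Math. Phys. \textbf{168} (1995), 609--641.

\bibitem{Hor1} T.~Horiguchi, \emph{Coordinate rings of regular semisimple Hessenberg varieties and cohomology rings of regular nilpotent Hessenberg varieties}, arXiv:2512.11565.

\bibitem{Hor2} T.~Horiguchi, \emph{Symmetric group actions on the coordinate ring of the lower unipotent group and the polynomial ring with quantum parameters}, arXiv:2609.28005.

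\bibitem{HS} T.~Horiguchi and T.~Shirato, \emph{Coordinate rings of regular nilpotent Hessenberg varieties in the open opposite Schubert cell}, arXiv:2302.06041.

\bibitem{Kim} B.~Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. \textbf{149} (1999), 129--148.

\bibitem{Kos78} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978), 101--184.

\bibitem{Kos96} B.~Kostant, \emph{Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$}, Selecta Math. \textbf{2} (1996), 43--91.

\bibitem{Kuz} A.~Kuznetsov, \emph{Laumon's resolution of Drinfeld's compactification is small}, Math. Res. Lett. \textbf{4} (1997), 349--364.

\bibitem{Rie} K.~Rietsch, \emph{Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 363--392.

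\bibitem{Sai} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem{SS} G.~Scheja and U.~Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

\end{thebibliography}

\end{document}
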